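\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\inv}{^{-1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Discrete series of amenable groups and $L^1$-projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a second countable amenable locally compact group $G$ we show that
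$L^1(G)$ determines the topology of the unitary dual at every
square-integrable representation $\pi$: a unitary representation weakly
contains $\pi$ as soon as its kernel in $L^1(G)$ is annihilated by $\pi$.
We also prove that the open points of the dual are exactly the integrable
representations, so that each of them is the support of a minimal projection
in $L^1(G)$. No unimodularity, type~I or connectedness assumption is made.
The proof compresses $L^1(G)$ by a projection living on the identity
component and applies a F{\o}lner argument to the resulting corner.
Applications concern uniqueness of $C^*$-norms and Hecke $C^*$-algebras.
\end{abstract}

\maketitle

\section*{Introduction}

An irreducible unitary representation $\pi$ of a locally compact group $G$ is
\emph{square-integrable}, respectively \emph{integrable}, if a non-zero
coefficient $x\mapsto\ip{\pi(x)\xi}{\xi}$ belongs to $L^2(G)$, respectively
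$L^1(G)$. An integrable representation gives rise to a minimal projection in
$L^1(G)$, and is therefore an open point of the dual $\widehat G$, see
\cite{DM, Ba, Va}. An open point, on the other hand, only provides a minimal
projection in $C^*(G)$. We are concerned with the problem of deciding
whether such a projection can be found in $L^1(G)$.

In general it cannot. The trivial representation of a non-compact Kazhdan
group is an open point, and $SL_2(\R)$ has discrete series which are open in
the reduced dual without being integrable. Positive results have been obtained
for groups of a special form. They include nilpotent Lie groups, modulo the
centre \cite{MW}, the groups $\R^d\rtimes\R$ studied by Gr\"ochenig, Kaniuth
and Taylor \cite{GKT}, and the semi-direct products with an abelian normal
subgroup and an open dual orbit treated by Kaniuth and Taylor \cite{KT} and by
F\"uhr \cite{Fu}. See \cite{AGST} for projections in $L^1(G)$ when $G$ is
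unimodular, and \cite{Gr, BB} for the relation between open points and
square-integrability when $G$ is connected. To our knowledge the problem has
remained open for amenable groups. We solve it in Theorem~\ref{open_points}:
\emph{every open point in the dual of a second countable amenable group is
integrable}.

The problem is a case of a wider one. The group $G$ is called
\emph{$*$-regular} if for every closed set $S\subset\widehat G$ and every
$\pi\notin S$ some function in $L^1(G)$ vanishes on $S$ but not at $\pi$.
Groups of polynomial growth are $*$-regular, and $*$-regular groups are
amenable \cite{BLSV}. However, there are solvable Lie groups for which
$L^1(G)$ even has more than one $C^*$-norm \cite{Bo}. In
Theorem~\ref{regularity} we show that \emph{for an amenable group the required
function always exists when $\pi$ is square-integrable}. Here $\pi$ need not
be open, and $G/G_0$ may be any amenable totally disconnected group. Infinite
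discrete groups have no square-integrable representations, so this does not
touch the question whether all discrete amenable groups are $*$-regular, for
which see \cite{AT}. Nor do we decide which compact open sets other than
points support $L^1$-projections.

The obstacle is that $L^1(G)$ has no usable functional calculus when $G$ has
exponential growth. If $G_0$ is compact we replace functional calculus by an
eigenvalue equation, which can be solved with compact support. The dimension
count behind this is known for discrete groups, see Elek \cite{El} and
\cite{DLMSY}. If $G_0$ is not compact we first cut down by a projection in
$L^1(G_0)$. This projection comes from an induction which forces us to
work with weights. Weighted corners of this kind occur in Poguntke's work
\cite{Po} on exponential groups, and our step for abelian normal subgroups
extends the construction in \cite{KT, Fu} to non-split extensions and
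non-compact stabilisers.

Section~\ref{start} collects what we need about square-integrable
representations and Mackey's little groups. Groups with compact identity
component are handled in section~\ref{compact}, the main point being
Proposition~\ref{compact_case}, and Lie groups in section~\ref{lie}. In
section~\ref{general} the two cases are joined by means of
Lemma~\ref{transfer}. The final section contains applications, and examples
which show the role of the hypotheses.

\smallskip
\noindent\textbf{Conventions.}
Locally compact groups are second countable and carry a left Haar measure.
We write $G_0$ for the identity component, $\Delta$ for the modular function,
$\lambda_G$ for the left regular representation and $L(G)$ for
$\lambda_G(G)''$. Lie groups may be disconnected. Representations on Hilbert
space are unitary and strongly continuous, $\prec$ denotes weak containment,
$c_\xi(x):=\ip{\pi(x)\xi}{\xi}$, and $P_\xi$ is the projection onto $\C\xi$.
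The terms square-integrable and integrable include irreducibility; the
square-integrable representations are the irreducible subrepresentations of
$\lambda_G$ \cite{DM}. Bounded measures are regarded as multipliers of $L^1(G)$
and $C^*(G)$.

A non-zero projection $p\in C^*(G)$ is minimal if $pC^*(G)p=\C p$. A point
$\pi\in\widehat G$ is open if and only if $\pi(p)\neq0$ for a minimal
projection $p$, cf.\ \cite{Va}. Then $\pi$ maps the closed ideal $J_\pi$
generated by $p$ isomorphically onto the compact operators, and in any
representation the essential subspace of $J_\pi$ is the $\pi$-isotypic
subspace. If $G$ is amenable then $\lambda_G$ is faithful on $C^*(G)$, so open
points are square-integrable.

\section{Square-integrable representations and little groups}\label{start}

For a square-integrable $\pi$ we let $Z_\pi$ be the projection of $L^2(G)$
onto its $\pi$-isotypic subspace. It is central in $L(G)$, and
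$Z_\pi L(G)\cong\mathcal B(H_\pi)$.

\begin{lem}\label{restriction}
If $\pi$ is a square-integrable representation of $G$ and $U$ is an open
subgroup, then $\pi|_U$ is a direct sum of square-integrable representations
of $U$.
\end{lem}

\begin{proof}
Let $E:L(G)\to L(U)$ be the canonical faithful normal conditional expectation.
Then $h:=E(Z_\pi)$ is central in $L(U)$, and its support dominates $Z_\pi$
because $E$ is faithful. For $\varepsilon>0$ put $c=1_{[\varepsilon,1]}(h)$.
The map
$$
y\mapsto Z_\pi E(y)(hc)\inv,
$$
with the inverse taken in $cL(U)$, is a normal conditional expectation of
$cZ_\pi L(G)c$ onto $cZ_\pi L(U)$. The range of a normal conditional
expectation defined on a type~I factor is a direct sum of type~I factors
\cite{To}. Letting $\varepsilon\to0$ we see that $\pi(U)''\cong Z_\pi L(U)$ is
such a sum, so $\pi|_U$ is a direct sum of irreducible representations. These
embed in $\lambda_G|_U$, which is a multiple of $\lambda_U$.
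\end{proof}

The next lemma is known, cf.\ \cite{DM, Ba}. We include a proof in the form
that we need.

\begin{lem}\label{projection}
Let $\pi$ be an irreducible representation of an amenable group $G$, and
$\xi$ a unit vector with $c_\xi\in L^1(G)$. Then $L^1(G)$ contains a minimal
projection $p$ of $C^*(G)$ with $\pi(p)=P_\xi$.
\end{lem}

\begin{proof}
Since $c_\xi\in L^2(G)$, the formula $V\eta(x)=\ip{\eta}{\pi(x)\xi}$ defines a
bounded intertwiner $H_\pi\to L^2(G)$ with $V^*V=\kappa1$, $\kappa>0$
\cite{DM}. Put $q=\kappa\inv V\xi\in L^1(G)\cap L^2(G)$. Then
$\pi(q)\xi=V^*q=\xi$, and $\lambda_G(b)q=\kappa\inv V\pi(b)\xi$ for
$b\in C^*(G)$. Hence $q$ is idempotent, and $bq=0$ if and only if
$\pi(b)\xi=0$. So the left ideal $C^*(G)q$ is isomorphic to $H_\pi$, which is a
simple module by Kadison's transitivity theorem. The Gelfand--Mazur theorem
now gives $qC^*(G)q=\C q$. In particular $qq^*q=tq$, where $t>0$ because
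$(qq^*)^2=tqq^*$. Then $p:=t\inv qq^*$ is a minimal projection, and $pq=q$
shows that $\pi(p)\xi=\xi$.
\end{proof}

We recall Mackey's construction \cite{Ma}. Let $N$ be a closed normal subgroup
of $G$ and $\sigma$ an irreducible representation of $N$ whose stabiliser
$$
B:=\{x\in G\mid \sigma(x\,\cdot\,x\inv)\cong\sigma\}
$$
is open. The pairs $(x,W)$, where $x\in B$ and $W$ is a unitary with
$W\sigma(n)W^*=\sigma(xnx\inv)$ for all $n\in N$, form a locally compact group.
Its quotient by $\{(n,\sigma(n))\mid n\in N\}$ is the \emph{little group}
$G'$, a central extension of $B/N$ by a circle.

Let $\theta$ be a representation of $G$, and write the $\sigma$-isotypic
subspace of $\theta|_N$ as $H_\sigma\otimes\K$. On this subspace
$\theta(x)=W\otimes\theta'(x,W)$ for $x\in B$, where $\theta'$ is a
representation of $G'$ on $\K$. We identify the central circle with $\T$ in
such a way that $\theta'(z)=z1$ for $z\in\T$, and call representations with
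this property \emph{genuine}. Elements outside $B$ move $H_\sigma\otimes\K$ to
an orthogonal subspace, so for $\xi\in H_\sigma$ and $\eta\in\K$ we have
\begin{equation}\label{coefficient}
c_{\xi\otimes\eta}(x)=
\begin{cases}
\ip{W\xi}{\xi}\,c_\eta(x,W)&\text{if }x\in B,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The map $\theta\mapsto\theta'$ is a bijection from the classes of irreducible
representations of $G$ whose restriction contains $\sigma$ onto the genuine
part of $\widehat{G'}$, with inverse $\rho\mapsto\Ind_B^G(W\otimes\rho)$.

\begin{lem}\label{little}
Suppose that $\pi\in\widehat G$ and that $\pi|_N$ contains $\sigma$.

\textnormal{(a)} If $\pi$ is square-integrable, then so is $\pi'$.

\textnormal{(b)} If $\pi'\prec\theta'$, then $\pi\prec\theta$.

\textnormal{(c)} If $\pi$ is open in $\widehat G$, then $\pi'$ is open in
$\widehat{G'}$.
\end{lem}

\begin{proof}
For (a), take $\theta=\lambda_G$, and let $A\subset G$ be the preimage of a
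compact subset of $G/N$. Multiplication by $1_A$ commutes with
$\lambda_G(N)$, so it acts on $H_\sigma\otimes\K$ as $1\otimes Q_A$. If
$\eta\in Q_A\K$, then $c_{\xi\otimes\eta}$ vanishes outside $AA\inv$ for every
$\xi$, so $c_\eta$ has compact support by \eqref{coefficient}. Such an $\eta$
generates a subrepresentation of $\lambda_{G'}$ \cite[13.8.6]{Di}. These
vectors are dense in $\K$, so $\theta'$ embeds in a multiple of
$\lambda_{G'}$, and hence so does its subrepresentation $\pi'$.

For (b), choose a non-zero vector $\xi\otimes\eta$ in $H_\pi$. By
\eqref{coefficient} its coefficient is a locally uniform limit of sums of
positive definite coefficients of $\theta$, and the vector is cyclic.

For (c), note that the genuine part of $\widehat{G'}$ is open. If $\pi'$ is not
open, it is therefore weakly contained in the sum of the other genuine
irreducible representations. By (b), $\pi$ is then weakly contained in a sum
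of irreducible representations different from $\pi$.
\end{proof}

\section{The case when $G_0$ is compact}\label{compact}

In this section $G$ is amenable and $G_0$ is compact. We fix a compact open
subgroup $U$, and normalise the Haar measure $\mu$ by $\mu(U)=1$. The finite
sums $e$ of minimal central projections of $C^*(U)$ belong to $C_c(G)$, and
they form an approximate identity for $C^*(G)$.

\begin{lem}\label{folner}
Suppose that $G$ is unimodular. Let $e$ be as above, $a=a^*\in eC_c(G)e$ and
$t\in\R\setminus\{0\}$. Then $\{f\in C_c(G)\mid a*f=tf\}$ is dense in
$\ker(\lambda_G(a)-t)$.
\end{lem}

\begin{proof}
Let $Q$ be the projection onto the eigenspace, and $Q_0\leq Q$ the projection
onto the closure of the compactly supported eigenfunctions. Both commute with
right translations and are dominated by $\lambda_G(e)$. The space $eL^2(G)$
consists of continuous functions. It is the orthogonal sum of the spaces
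$eL^2(Ux)$, which have a common finite dimension $D$ and are permuted
transitively by right translations. Each coset $Ux$ has measure $1$ by
unimodularity. Hence there are numbers $\delta_0\leq\delta\leq D$ with
$$
\Tr(1_FQ1_F)=\delta\mu(F),\qquad \Tr(1_FQ_01_F)=\delta_0\mu(F)
$$
whenever $F$ is a finite union of cosets $Ux$. It is enough to show that
$\delta\leq\delta_0$, for then $(Q-Q_0)1_{Ux}=0$ for all $x$.

Choose a compact symmetric set $S=USU$ containing $U$ and $\supp a$, and let
$\varepsilon>0$. By amenability there is a compact set $A$ of positive measure
with $\mu(S^2A)\leq(1+\varepsilon)\mu(A)$ \cite{EG}. Then $F:=UA$ satisfies
$\mu(S^2F\setminus F)\leq\varepsilon\mu(F)$. The range of $1_{S^2F}Q$ has
dimension at least $\Tr(1_{S^2F}Q1_{S^2F})\geq\delta\mu(F)$. So the subspace
$M$ of functions in this range which vanish on $S^2F\setminus F$ has
$$
\dim M\geq(\delta-\varepsilon D)\mu(F).
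$$
A function $f\in M$ is supported in $F$ and agrees on $S^2F$ with an
eigenfunction. As $a*f(x)$ only depends on the values of $f$ on $Sx$, the
equation $a*f(x)=tf(x)$ holds for $x\in SF$, and for $x\notin SF$ both sides
vanish. Thus $M$ lies in the ranges of both $Q_0$ and $1_F$, whence
$\dim M\leq\delta_0\mu(F)$. Now let $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{compact_case}
Let $\pi$ be a square-integrable representation of $G$, and $J$ a closed ideal
of $C^*(G)$ with $\pi(J)\neq0$. Then there are $a=a^*$ and $f$ in $C_c(G)$, and
a number $t>\|a+J\|$, such that $a*f=tf$ and $\pi(f)\neq0$. In particular
$f\in J$.
\end{prop}

\begin{proof}
The last claim follows from $t\|f+J\|\leq\|a+J\|\,\|f+J\|$.

Assume first that $G$ is unimodular. Take a positive $b\in J$ with
$\|\pi(b)\|=1$, and then $e$ and $a=a^*\in eC_c(G)e$ with $\|a-b\|<1/4$. The
Plancherel trace is finite on $e$, so $eL(G)e$ is a finite von Neumann algebra,
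and $\pi(e)$ has finite rank. Hence $\pi(a)$ has an eigenvalue $t>3/4$. So
$Z_\pi$ does not vanish on $\ker(\lambda_G(a)-t)$, and Lemma~\ref{folner}
gives $f\in C_c(G)$ with $a*f=tf$ and $Z_\pi f\neq0$. Then
$Z_\pi\lambda_G(f)k=(Z_\pi f)*k$ is non-zero for some $k\in C_c(G)$, that is,
$\pi(f)\neq0$.

In general $N:=\ker\Delta$ is an open, amenable and unimodular subgroup. The
compact group $K$ of characters of $G/N$ acts on $C^*(G)$ by
$\gamma_\chi(f)=\chi f$, and the characters $\Delta^{is}$, $s\in\R$, are dense
in $K$. The imaginary powers of the formal degree operator of \cite{DM}
implement equivalences $\pi\cong\pi\otimes\Delta^{is}$, so $\ker\pi$ is fixed
by $K$. Let $X$ be the hull of $J$ in the primitive ideal space. Then $KX$ is
closed, because $K$ is compact, and it does not contain $\ker\pi$. Hence $\pi$
does not vanish on the $K$-invariant ideal $J_0\subset J$ with hull $KX$.

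Take a positive $b\in J_0$ with $\pi(b)\neq0$. The element
$\int_K\gamma_\chi(b)\,d\chi$ lies in $J\cap C^*(N)$ and is not annihilated by
$\pi$. By Lemma~\ref{restriction} some square-integrable subrepresentation of
$\pi|_N$ is non-zero on $J\cap C^*(N)$, and we apply the first part to it.
\end{proof}

\begin{cor}\label{cuspidal}
If $\pi$ is open in $\widehat G$, then $J_\pi$ contains a minimal projection
belonging to $C_c(G)$, and $c_\xi$ has compact support for some $\xi\neq0$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{compact_case} to $J_\pi$. The essential norm of
$\pi(a)$ is less than $t$, so $f\in J_\pi$ has finite rank. Its range
projection $r$ is a polynomial without constant term in $ff^*$, and so lies in
$C_c(G)$. The algebra $rC_c(G)r$ is dense in the matrix algebra $rC^*(G)r$,
hence equal to it, and therefore contains a minimal projection $p$. If
$\pi(p)=P_\xi$ with $\|\xi\|=1$, then $p\delta_xp=c_\xi(x)p$. Consequently
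$c_\xi(x)\|p\|_2^2=\ip{\lambda_G(x)p}{p}$, which has compact support.
\end{proof}

\section{The case of Lie groups}\label{lie}

For a Lie group $G$ with Lie algebra $\g$ and radical $\mathfrak r$ we put
$\n(G):=[\g,\mathfrak r]$. Recall that $\n(G)$ is a nilpotent ideal which acts
by nilpotent operators in every finite-dimensional representation of $\g$, and
that $\g/\n(G)$ is reductive \cite[Ch.~I, \S\S5--6]{Bou}. If $G$ is amenable,
then the Levi factors of $\g$ are compact.

\begin{defn}
A \emph{weight} on $G$ is an upper semicontinuous submultiplicative function
$\omega:G\to[1,\infty)$. It is \emph{moderate} if $t\mapsto\omega(\exp tY)$
has polynomial growth for every $Y\in\n(G)$. An irreducible representation is
\emph{strongly integrable} if for each moderate weight $\omega$ there is
$\xi\neq0$ with $\int_G|c_\xi|\,\omega<\infty$.
\end{defn}

Weights are locally bounded. Products of moderate weights are moderate, and
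so is $\max(1,\|R(\cdot)\|)$ for any continuous homomorphism
$R:G\to GL_d(\R)$.

\begin{lem}\label{weights}
Let $\omega$ be a moderate weight on an amenable Lie group $G$.

\textnormal{(a)} If $\phi:H\to G$ is a homomorphism of Lie groups, then
$\omega\circ\phi$ is moderate.

\textnormal{(b)} If $N$ is a closed normal subgroup, then
$\omega_N(xN):=\inf_{n\in N}\omega(xn)$ is a moderate weight on $G/N$. If $N$
is compact, then $\omega(x)\leq C\omega_N(xN)$ for a constant $C$.
\end{lem}

\begin{proof}
The algebra $\g/\n(G)$ is the sum of an abelian and a compact semisimple
algebra, so it has a faithful representation by skew-symmetric matrices. In
this representation $d\phi(\n(H))$ acts nilpotently, hence trivially. So
$d\phi(\n(H))\subset\n(G)$, which gives (a). In (b), $\omega_N$ is clearly a
weight, it is moderate because $\n(G)$ maps onto $\n(G/N)$, and we can take
$C=\sup_N\omega$.
\end{proof}

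In the next three lemmas $G$ is an amenable Lie group with a central subgroup
$\T$, and $\pi$ is a genuine square-integrable representation. Further, $N$ is a
closed normal subgroup containing $\T$ such that $V:=N/\T$ is a non-zero
vector group. We call $V$ \emph{unipotent} if its Lie algebra lies in
$\n(G/\T)$. In that case Lemma~\ref{weights}(b) and the choice of a basis of
$V$ show that each moderate weight satisfies, for some $C$ and $k$,
\begin{equation}\label{polynomial}
\omega(n)\leq C(1+|v|)^k\quad\text{for } n\in N,\ v=n\T.
\end{equation}

Suppose first that the centre of $N$ is $\T$. By the Stone--von Neumann
theorem $\pi|_N$ is a multiple of the Schr\"odinger representation $\sigma$,
whose stabiliser is $G$. We form $G'$ and $\pi'$ as in section~\ref{start}.

\begin{lem}\label{heisenberg}
Suppose that the centre of $N$ is $\T$. If $G/N$ is finite, or if $V$ is
unipotent and $\pi'$ is strongly integrable, then $\pi$ is strongly integrable.
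\end{lem}

\begin{proof}
Identify $V$ with a complement of the centre in the Lie algebra of $N$. The
bracket is given by a symplectic form $\beta$ on $V$. Let $G_1$ be the group of
$h\in G$ with $\Ad(h)V=V$, and put $A_h=\Ad(h)|_V$, a symplectic map. Since
$\beta$ is non-degenerate, $N/\T$ acts simply transitively on the complements
of the centre. So every element of $G$ is uniquely of the form $\exp(v)h$ with
$v\in V$ and $h\in G_1$, we have $G_1/\T\cong G/N$, and $dv\,dh$ is a left Haar
measure.

Choose coordinates $V=\R^{2d}$ in which $\beta$ is standard, and write
$\sigma_u=\sigma(\exp u)$. The Gaussian unit vector $\varphi$ satisfies
$\ip{\sigma_u\varphi}{\varphi}=e^{-|u|^2/4}$. Let $W$ implement conjugation by
$h\in G_1$, and put $\psi=\sigma_vW\varphi$. Moyal's identity \cite{Fo} gives
\begin{align*}
|\ip{\psi}{\varphi}|^2
&=(2\pi)^{-d}\int_V\ip{\sigma_u\psi}{\psi}\,
\overline{\ip{\sigma_u\varphi}{\varphi}}\,du\\
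&=(2\pi)^{-d}\int_Ve^{i\beta(u,v)}e^{-(|A_h\inv u|^2+|u|^2)/4}\,du.
\end{align*}
As a function of $v$ this is a Gaussian, with value at most $1$ at $v=0$. Since
$\|A_h\inv\|=\|A_h\|\geq1$, the quadratic form $|A_h\inv u|^2+|u|^2$ is at most
$2\|A_h\|^2|u|^2$, and we get
$|\ip{\psi}{\varphi}|\leq\exp(-|v|^2/4\|A_h\|^2)$. For $\eta\in H_{\pi'}$ the
function $|c_\eta|$ lives on $G/N$, and \eqref{coefficient} yields
$$
\int_G|c_{\varphi\otimes\eta}|\,\omega\leq
\int_{G_1}|c_\eta(h)|\,\omega(h)
\int_V\omega(\exp v)e^{-|v|^2/4\|A_h\|^2}\,dv\,dh.
$$
By submultiplicativity $\omega(\exp v)$ grows at most exponentially, which
settles the case when $G/N$ is finite. If $V$ is unipotent, the inner integral
is at most a constant times $\|A_h\|^{k+2d}$ by \eqref{polynomial}. By
Lemma~\ref{weights}, $\omega(h)\|A_h\|^{k+2d}$ is dominated by a multiple of a
moderate weight on $G/N$, and this pulls back to a moderate weight on $G'$.
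So the right hand side is finite for some $\eta\neq0$.
\end{proof}

Suppose next that $N$ is abelian, so that $N\cong\T\times V$. We identify the
set $X$ of genuine characters of $N$ with $V^*$ by $y(z,v)=ze^{i\ip yv}$. The
group $G$ acts on $X$ by affine maps. For $Y\in\g$ we denote by $Y^\sharp$ the
vector field given by $Y^\sharp u(y)=\frac d{dt}u(\exp(tY)y)|_{t=0}$.

\begin{lem}\label{orbit}
If $N$ is abelian, then there is $x\in X$ such that the fields $Y^\sharp$ span
the tangent space of $X$ at every point of the orbit $O:=Gx$, and such that
$\pi\cong\Ind_{G_x}^G\rho$ for a square-integrable representation $\rho$ of
$G_x/\ker x$ which restricts to a multiple of $x$ on $N$.
\end{lem}

\begin{proof}
Diagonalising the right translations by $N$ gives
$\lambda_G=\int^\oplus_{\widehat N}\Ind_N^Gy\,dy$. These translations preserve
$Z_\pi L^2(G)=H_\pi\otimes\K$ and act on the second factor. By uniqueness of the
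disintegration over a given diagonal algebra \cite[8.2.4]{Di}, the fibres of
$Z_\pi L^2(G)$ are almost all multiples of $\pi$. So $\pi$ embeds in
$\Ind_N^Gx$ for some $x$, necessarily in $X$, and the spectral measure of
$\pi|_N$ is concentrated on $O=Gx$. It is also absolutely continuous, since
$\lambda_G|_N$ is a multiple of $\lambda_N$. Thus $O$ has positive Lebesgue
measure. By Sard's theorem the orbit map $G\to X$ has a regular point, and by
homogeneity it is a submersion.

Finally, $\Ind_N^Gx$ is induced from the representation $\Ind_N^{G_x}x$ of
$G_x$, and the associated system of imprimitivity is the spectral measure of
$N$. By the imprimitivity theorem $\pi$ is induced from an irreducible
subrepresentation $\rho$ of $\Ind_N^{G_x}x$. As $N/\ker x$ is compact, the
latter is contained in the regular representation of $G_x/\ker x$.
\end{proof}

\begin{lem}\label{abelian}
In the situation of Lemma~\ref{orbit}, if $V$ is unipotent and $\rho$ is
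strongly integrable, then $\pi$ is strongly integrable.
\end{lem}

\begin{proof}
Let $\omega$ be a moderate weight. By \eqref{polynomial} there is an integer
$m\geq1$ with $\int_N\omega(z,v)(1+|v|^2)^{-m}\,dz\,dv<\infty$. Put
$b(g)=\max(1,\|\Ad g\inv\|)$, and consider the moderate weight
$$
w:=\bigl(\omega\,b^{2m+\dim N}\bigr)_N
$$
on $G/N$. Let $j(g)$ be the absolute value of the Jacobian of $g$ on $X$, and
put $H=G_x/N$. By Lemma~\ref{weights} and the hypothesis there is $\eta\neq0$
with
\begin{equation}\label{eta}
\int_H|c_\eta|\,j^{-1/2}w<\infty.
\end{equation}

Let $P$ be the spectral measure of $\pi|_N$, and let $\nu_{\zeta,\zeta'}$
denote the complex measure $\ip{P(\cdot)\zeta}{\zeta'}$ on $X$. We first find a
vector $\xi_0$ for which the total variation
$$
F(g):=\|\nu_{\pi(g)\xi_0,\xi_0}\|,
$$
which only depends on $gN$, lies in $L^1(G/N,w)$. Choose a compact
neighbourhood $\Omega$ of $x$ in the open set $O$, and a Borel map $s:O\to G$
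with $s(y)x=y$ and $s(\Omega)$ relatively compact. Realise $\pi$ on
$L^2(O,H_\rho)$ by
$$
\pi(g)\zeta(y)=j(g)^{-1/2}\rho\bigl(s(y)\inv g\,s(g\inv y)\bigr)\zeta(g\inv y).
$$
Then $P$ acts by multiplication, and for $\xi_0:=1_\Omega\eta$ we get
$$
F(g)=j(g)^{-1/2}\int_{\Omega\cap g\Omega}
\bigl|c_\eta\bigl(s(y)\inv g\,s(g\inv y)\bigr)\bigr|\,dy.
$$
For fixed $y\in\Omega$, the elements of $G/N$ with $g\inv y\in\Omega$ are
uniquely of the form $g=s(y)\,h\,s(y')\inv$ with $h\in H$ and $y'\in\Omega$.
For them the integrand is $|c_\eta(h)|$, and $j(g)^{-1/2}w(g)$ is at most a
constant times $j(h)^{-1/2}w(h)$. The image under $g\mapsto h$ of the Haar
measure on this set does not depend on $y$, and it is left invariant and
finite on compact sets. Hence Fubini's theorem and \eqref{eta} give
$F\in L^1(G/N,w)$.

For $f_1,f_2\in C_c^\infty(G)$ we have
$$
\|\nu_{\pi(g)\pi(f_1)\xi_0,\,\pi(f_2)\xi_0}\|\leq
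\iint|f_1(g_1)f_2(g_2)|\,F(g_2\inv gg_1)\,dg_1\,dg_2,
$$
so these functions of $g$ also lie in $L^1(G/N,w)$. Fix $f\in C_c^\infty(G)$
with $\xi:=\pi(f)\xi_0\neq0$, and $\chi\in C_c^\infty(O)$ equal to $1$ on
$(\supp f)\Omega$. With $e_v(y)=e^{i\ip yv}$ we then have
$$
c_\xi(vg)=\nu_{\pi(g)\xi,\xi}(\chi e_v)\quad\text{for } v\in V,\ g\in G.
$$

Differentiating the covariance relation for $P$ shows that
\begin{equation}\label{leibniz}
\nu_{\zeta,\zeta'}(Y^\sharp u)=\nu_{Y\zeta,\zeta'}(u)+\nu_{\zeta,Y\zeta'}(u)
\end{equation}
for smooth vectors $\zeta,\zeta'$ and $u\in C_c^\infty(X)$. Let $\nabla^2$ be
the Laplacian of $X$. As the fields $Y^\sharp$ span the tangent spaces on $O$,
the operator $u\mapsto\chi(1-\nabla^2)^mu$ can be written as
$u\mapsto\sum_\alpha Y^\sharp_\alpha(a_\alpha u)$, where
$a_\alpha\in C_c^\infty(O)$ and $Y_\alpha$ runs over the words of length at
most $2m$ in a basis of $\g$. We apply this to $e_v$, and use \eqref{leibniz}
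together with $Y\pi(g)=\pi(g)\Ad(g\inv)Y$. The result is
$$
(1+|v|^2)^m|c_\xi(vg)|\leq C\,b(g)^{2m}F_m(g),\qquad
F_m(g):=\sum_{\alpha,\alpha'}\|\nu_{\pi(g)Y_\alpha\xi,\,Y_{\alpha'}\xi}\|.
$$
Each $Y_\alpha\xi$ lies in $\pi(C_c^\infty(G))\xi_0$, so $F_m\in L^1(G/N,w)$.
The Jacobian of conjugation by $g\inv$ on $N$ is at most $b(g)^{\dim N}$, and
hence
$$
\int_N|c_\xi(gn)|\,\omega(gn)\,dn\leq C'\omega(g)\,b(g)^{2m+\dim N}F_m(g).
$$
The left hand side and $F_m(g)$ only depend on $gN$. Taking the infimum over
this coset bounds the left hand side by $C'w(gN)F_m(g)$, and integration over
$G/N$ finishes the proof.
\end{proof}

\begin{prop}\label{lie_case}
Square-integrable representations of amenable Lie groups are strongly
integrable.
\end{prop}

\begin{proof}
Replacing $G$ by $G\times\T$, we may assume that $G$ has a central subgroup
$\T$ and that $\pi$ is genuine. We use induction on $\dim G$.

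If $\dim G=1$, then the genuine part of $L(G)$ is a twisted von Neumann
algebra of the discrete group $G/\T$, so it is finite. Then $\pi$ is
finite-dimensional. Since its coefficients vanish at infinity, $G$ is compact,
and there is nothing to prove.

For the induction step, let $C$ be the largest compact normal subgroup of
$G_0$. An irreducible constituent of $\pi|_C$ is fixed by $G_0$, so it has a
little group $G'$, with $G'_0/\T=G_0/C$. By Lemma~\ref{little}(a), $\pi'$ is
square-integrable. By \eqref{coefficient} and Lemma~\ref{weights}, $\pi$ is
strongly integrable if $\pi'$ is. As $\dim G'\leq\dim G$, we may assume that
$L:=G_0/\T$ is non-trivial and has no non-trivial compact normal subgroup.

Suppose that $\n(L)=0$. The semisimple part of $L$ is then compact and normal,
hence trivial, and $L$ is a vector group. The centre of $G_0$ is the preimage
of a subspace of $L$. If this subspace were non-zero we would contradict
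Lemma~\ref{orbit}, because $G_0$ acts trivially on the characters of its
centre. So the centre of $N:=G_0$ is $\T$. The little group is one-dimensional
and $\pi'$ is square-integrable, so $G/N$ is finite by the case $\dim G=1$.
Now Lemma~\ref{heisenberg} applies.

Suppose that $\n(L)\neq0$. The closure of $\exp\n(L)$ is a connected nilpotent
group. Its maximal torus is normal in $L$, hence trivial. So this closure is
simply connected, and therefore equal to $\exp\n(L)$. Its centre $V$ is a
unipotent vector group which is normal in $G/\T$. Let $N$ be the preimage of
$V$ in $G$. If the centre of $N$ is $\T$ we use Lemma~\ref{little}(a) and
Lemma~\ref{heisenberg}. Otherwise we replace $N$ by its centre and use
Lemmas~\ref{orbit} and~\ref{abelian}. The induction hypothesis applies in both
cases, since $G'$ and $G_x/\ker x$ are amenable Lie groups of dimension smaller
than that of $G$, with a central circle on which $\pi'$, respectively $\rho$,
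is genuine.
\end{proof}

\section{The general case}\label{general}

Let $G$ be an amenable locally compact group and $\pi$ a square-integrable
representation of $G$.

\begin{lem}\label{component}
The restriction of $\pi$ to $G_0$ contains an integrable representation
$\sigma$ whose stabiliser is open.
\end{lem}

\begin{proof}
Choose an open subgroup $U$ with $U/G_0$ compact. By Lemma~\ref{restriction},
$\pi|_U$ contains a square-integrable $\sigma_1$. The group $U$ has arbitrarily
small compact normal subgroups $K$ with $U/K$ a Lie group \cite{MZ}. For small
$K$ there are non-zero $K$-fixed vectors, and then $\sigma_1$ is trivial on $K$
by irreducibility. The quotient $U/KG_0$ is a totally disconnected Lie group,
so $KG_0$ is open. By Lemma~\ref{restriction} again, $\sigma_1$ contains a
square-integrable representation $\sigma_2$ of $KG_0$. It factors through the
amenable Lie group $KG_0/K\cong G_0/(G_0\cap K)$, so $\sigma:=\sigma_2|_{G_0}$
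is integrable by Proposition~\ref{lie_case}. Its stabiliser contains $KG_0$.
\end{proof}

We fix such a $\sigma$, a unit vector $\xi\in H_\sigma$ with
$c_\xi\in L^1(G_0)$, and the projection $p\in L^1(G_0)$ given by
Lemma~\ref{projection}. Let $B$ be the stabiliser and $G'$ the little group of
$\sigma$. Then $G'$ is amenable with identity component $\T$, so
section~\ref{compact} applies to it. Since $p$ is minimal in $C^*(G_0)$, every
representation $\theta$ of $G$ satisfies $\theta(p)=P_\xi\otimes1$; here
operators on $H_\sigma\otimes\K$ are extended by zero. The next lemma shows
that the corner $pC_c(G)p$ of $L^1(G)$ accounts for all of $C_c(G')$.

\begin{lem}\label{transfer}
For every $\psi\in C_c(G')$ there is $k\in C_c(G)$ such that
$$
\theta(p*k*p)=P_\xi\otimes\theta'(\psi)
$$
for all representations $\theta$ of $G$.
\end{lem}

\begin{proof}
We have $\theta'(x,zW)=\bar z\,\theta'(x,W)$ for $|z|=1$. After averaging over
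the circle we may therefore assume that $\psi(x,zW)=z\psi(x,W)$. Then
$\psi\theta'$ is a function on $B/G_0$, and its integral is $\theta'(\psi)$.

The function $r(x):=|\ip{W\xi}{\xi}|^2$ is well-defined and continuous on $B$.
As $\sigma$ is irreducible, $r$ does not vanish identically on any coset of
$G_0$. So there is $0\leq m\in C_c(B)$ such that
$d(xG_0):=\int_{G_0}m(xn)r(xn)\,dn$ is positive on the image of $\supp\psi$.
Put
$$
k(x)=\frac{m(x)}{d(xG_0)}\,\overline{\ip{W\xi}{\xi}}\,\psi(x,W)
$$
where $\psi(x,W)\neq0$, and $k=0$ elsewhere. This does not depend on $W$, and
$k\in C_c(G)$. With the Haar measures normalised by Weil's formula,
$$
\theta(p*k*p)=P_\xi\otimes\int_Bk(x)\ip{W\xi}{\xi}\,\theta'(x,W)\,dx
=P_\xi\otimes\int_{B/G_0}\psi\theta'.\qedhere
$$
\end{proof}

We can now prove our two main results.

\begin{thm}\label{regularity}
Let $G$ be a second countable amenable locally compact group, $\pi$ a
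square-integrable representation, and $\theta$ any unitary representation of
$G$. Then $\pi\prec\theta$ if and only if
$$
L^1(G)\cap\ker\theta\subset\ker\pi.
$$
\end{thm}

\begin{proof}
The condition is clearly necessary. Suppose that $\pi$ is not weakly contained
in $\theta$. By Lemma~\ref{little}, $\pi'$ is square-integrable and does not
vanish on the ideal $\ker\theta'$ of $C^*(G')$. Proposition~\ref{compact_case}
gives $\psi\in C_c(G')$ with $\theta'(\psi)=0$ and $\pi'(\psi)\neq0$. With $k$
as in Lemma~\ref{transfer}, the function $f=p*k*p\in L^1(G)$ satisfies
$\theta(f)=0$ and $\pi(f)\neq0$.
\end{proof}

\begin{thm}\label{open_points}
Let $G$ be a second countable amenable locally compact group. For
$\pi\in\widehat G$ the following are equivalent.

\textnormal{(a)} The point $\pi$ is open in $\widehat G$.

\textnormal{(b)} The representation $\pi$ is integrable.

\textnormal{(c)} There is a projection in $L^1(G)$ which has rank one in $\pi$
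and vanishes in every other irreducible representation.
\end{thm}

\begin{proof}
Lemma~\ref{projection} shows that (b) implies (c). Also (c) implies (a), since
the set where an element of $C^*(G)$ does not vanish is open.

Assume (a). Then $\pi$ is square-integrable, and $\pi'$ is open by
Lemma~\ref{little}(c). By Corollary~\ref{cuspidal} there is $\eta\neq0$ such
that $c_\eta$ has compact support in $G'$. By \eqref{coefficient},
$$
\int_G|c_{\xi\otimes\eta}|=\int_{B/G_0}|c_\eta|\,I,\qquad\text{where}\quad
I(xG_0):=\int_{G_0}|\ip{W\sigma(n)\xi}{\xi}|\,dn.
$$
It remains to see that $I$ is locally bounded. The function
$p_x:=\delta_{x\inv}*p*\delta_x\in L^1(G_0)$ has the same norm as $p$, and
$\sigma(p_x)=W^*P_\xi W$. Therefore
$$
\ip{W\sigma(n)\xi}{\xi}\ip{\xi}{W\xi}=\ip{\sigma(p_x)\sigma(n)\xi}{\xi}
=\int_{G_0}p_x(l)\,c_\xi(ln)\,dl,
$$
and integration in $n$ gives
$I(xG_0)\,|\ip{W\xi}{\xi}|\leq\|p\|_1\|c_\xi\|_1$. The continuous function
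$x\mapsto|\ip{W\xi}{\xi}|$ is non-zero somewhere on each coset of $G_0$ in $B$,
so $I$ is locally bounded and (b) holds.
\end{proof}

\section{Applications}\label{applications}

Connected groups for which $L^1(G)$ has a unique $C^*$-norm were studied in
\cite{Bo}. The following criterion puts no restriction on $G/G_0$.

\begin{cor}
Suppose that $G$ is amenable and that the square-integrable representations
are dense in $\widehat G$; this holds for instance if $\lambda_G$ is a direct
sum of irreducible representations. Then $L^1(G)$ has a unique $C^*$-norm.
\end{cor}

\begin{proof}
Any $C^*$-norm has the form $\|\theta(\cdot)\|$ for a representation $\theta$
which is injective on $L^1(G)$. By Theorem~\ref{regularity} the support of
$\theta$ contains a dense subset of $\widehat G$, so $\theta$ is faithful on
$C^*(G)$.
\end{proof}

Next let $\Gamma$ be a countable group, $\Lambda$ a commensurated subgroup, and
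$\chi$ a character of $\Lambda$ with finite range whose kernel has trivial core
in $\Gamma$. Extending the construction in \cite{Tz}, Landstad and Larsen
\cite[\S\S1--2]{LL} associate to these data a totally disconnected Schlichting
completion $G$ and a projection $p_\chi\in C_c(G)$ such that the generalised
Hecke algebra $\mathcal H_\chi(\Gamma,\Lambda)$ is $*$-isomorphic to
$p_\chi C_c(G)p_\chi$.

\begin{cor}
If $G$ is amenable, then every minimal projection in the completion
$p_\chi C^*(G)p_\chi$ is Murray--von Neumann equivalent to a projection in
$\mathcal H_\chi(\Gamma,\Lambda)$.
\end{cor}

\begin{proof}
Such a projection is minimal in $C^*(G)$, so it lies in $J_\pi$ for an open
point $\pi$ with $\pi(p_\chi)\neq0$. By Corollary~\ref{cuspidal} there is a
minimal projection $q\in J_\pi\cap C_c(G)$. Choose $k\in C_c(G)$ with
$v:=p_\chi kq\neq0$. Then $vv^*/\|v\|^2$ is a rank one projection of $J_\pi$
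which lies in $p_\chi C_c(G)p_\chi$, and all rank one projections in
$p_\chi J_\pi p_\chi$ are equivalent.
\end{proof}

\begin{ex} (Square-integrable representations which are not open, cf.\
\cite{Gr, MP}.)
Let $\ell$ run over an infinite set of primes with $\sum1/\ell<\infty$, put
$A=\bigoplus\F_\ell$, and let $G=A\rtimes\prod\F_\ell^\times$. The free orbit
$O=\prod\F_\ell^\times$ in $\widehat A=\prod\F_\ell$ has measure
$\prod(1-1/\ell)>0$, so the representation $\pi$ induced from a point of $O$ is
square-integrable. Since $O$ has empty interior, $\pi$ is not open, and hence
not integrable. Thus Theorem~\ref{regularity} covers more representations than
Theorem~\ref{open_points}, and square-integrability cannot be added to the
equivalent conditions of the latter.
\end{ex}

\begin{ex} (The role of the hypotheses.)
The discrete series representation of $SL_2(\R)$ with lowest weight $2$ is open
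in the reduced dual and is not integrable. So amenability cannot be dropped
from Theorem~\ref{open_points}, even if $\widehat G$ is replaced by the reduced
dual. If $G$ is one of the solvable Lie groups from \cite{Bo} whose
$L^1$-algebra has several $C^*$-norms, then some representation $\theta$ is
injective on $L^1(G)$ but does not weakly contain all of $\widehat G$. So
Theorem~\ref{regularity} does not extend to arbitrary irreducible
representations of amenable groups.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AGST} M. Alaghmandan, M. Ghandehari, N. Spronk and K. F. Taylor,
\emph{Projections in $L^1(G)$; the unimodular case}, arXiv:1510.09068.

\bibitem{AT} A. Austad and H. Thiel, \emph{The ideal separation property for
reduced group $C^*$-algebras}, arXiv:2408.14880.

\bibitem{Ba} B. A. Barnes, \emph{The role of minimal idempotents in the
representation theory of locally compact groups}, Proc. Edinburgh Math. Soc.
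\textbf{23} (1980).

\bibitem{BB} I. Belti\c t\u a and D. Belti\c t\u a, \emph{Square-integrable
representations and the coadjoint action of solvable Lie groups},
arXiv:2111.01034.

\bibitem{Bo} J. Boidol, \emph{Group algebras with a unique $C^*$-norm},
J. Funct. Anal. \textbf{56} (1984), 220--232.

\bibitem{BLSV} J. Boidol, H. Leptin, J. Sch\"urman and D. Vahle, \emph{R\"aume
primitiver Ideale von Gruppenalgebren}, Math. Ann. \textbf{236} (1978), 1--13.

\bibitem{Bou} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 1--3},
Springer, 1989.

\bibitem{Di} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem{DLMSY} J. Dodziuk, P. Linnell, V. Mathai, T. Schick and S. Yates,
\emph{Approximating $L^2$-invariants and the Atiyah conjecture}, Comm. Pure
Appl. Math. \textbf{56} (2003), 839--873.

\bibitem{DM} M. Duflo and C. C. Moore, \emph{On the regular representation of
a nonunimodular locally compact group}, J. Funct. Anal. \textbf{21} (1976),
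209--243.

\bibitem{El} G. Elek, \emph{On the analytic zero divisor conjecture of
Linnell}, Bull. London Math. Soc. \textbf{35} (2003), 236--238.

\bibitem{EG} W. R. Emerson and F. P. Greenleaf, \emph{Covering properties and
F{\o}lner conditions for locally compact groups}, Math. Z. \textbf{102} (1967),
370--384.

\bibitem{Fo} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton
University Press, 1989.

\bibitem{Fu} H. F\"uhr, \emph{Coorbit spaces and wavelet coefficient decay over
general dilation groups}, Trans. Amer. Math. Soc. \textbf{367} (2015),
7373--7401.

\bibitem{Gr} P. Green, \emph{Square-integrable representations and the dual
topology}, J. Funct. Anal. \textbf{35} (1980), 279--294.

\bibitem{GKT} K. Gr\"ochenig, E. Kaniuth and K. F. Taylor, \emph{Compact open
sets in duals and projections in $L^1$-algebras of certain semi-direct product
groups}, Math. Proc. Cambridge Philos. Soc. \textbf{111} (1992), 545--556.

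\bibitem{KT} E. Kaniuth and K. F. Taylor, \emph{Minimal projections in
$L^1$-algebras and open points in the dual spaces of semi-direct product
groups}, J. London Math. Soc. \textbf{53} (1996), 141--157.

\bibitem{LL} M. B. Landstad and N. S. Larsen, \emph{Generalised Hecke algebras
and $C^*$-completions}, Internat. J. Math. \textbf{20} (2009), 45--76.

\bibitem{Ma} G. W. Mackey, \emph{Unitary representations of group extensions.
I}, Acta Math. \textbf{99} (1958), 265--311.

\bibitem{MP} G. Mauceri and M. A. Picardello, \emph{Noncompact unimodular
groups with purely atomic Plancherel measures}, Proc. Amer. Math. Soc.
\textbf{78} (1980), 77--84.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation
groups}, Interscience, 1955.

\bibitem{MW} C. C. Moore and J. A. Wolf, \emph{Square integrable
representations of nilpotent groups}, Trans. Amer. Math. Soc. \textbf{185}
(1973), 445--462.

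\bibitem{Po} D. Poguntke, \emph{Algebraically irreducible representations of
$L^1$-algebras of exponential Lie groups}, Duke Math. J. \textbf{50} (1983),
1077--1106.

\bibitem{To} J. Tomiyama, \emph{On the projection of norm one in
$W^*$-algebras, III}, T\^ohoku Math. J. \textbf{11} (1959), 125--129.

\bibitem{Tz} K. Tzanev, \emph{Hecke $C^*$-algebras and amenability},
J. Operator Theory \textbf{50} (2003), 169--178.

\bibitem{Va} A. Valette, \emph{Minimal projections, integrable representations
and property (T)}, Arch. Math. \textbf{43} (1984), 397--406.

\end{thebibliography}

\end{document}
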